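\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setenumerate[0]{label=\textnormal{(\alph*)}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\y}{\mathbf y}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bV}{\mathbf V}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathfrak B}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\lb}{\lambda_{\mathrm b}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\phi}{\varphi}
\allowdisplaybreaks

\begin{document}
\title[Bar-mode instability of the Larson--Penston collapse]{Bar-mode instability of the Larson--Penston collapse for the gravitational Euler--Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}
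\maketitle

\begin{abstract}
The Larson--Penston solution is the basic self-similar implosion of the isothermal Euler--Poisson system. Guo, Had\v zi\'c, Jang and Schrecker proved that it is nonlinearly stable under radial perturbations. We prove that it is unstable without spherical symmetry, even among irrotational flows. The linearized operator has a positive eigenvalue with five analytic quadrupolar eigenfunctions, as Hanawa and Matsumoto predicted numerically in 1999. We construct non-spherical solutions that leave the Larson--Penston solution along these modes. We also show that the data whose evolution stays near a Larson--Penston solution until collapse form a set of codimension at least five. The profile is not explicit, and the proof uses no computer assistance.
\end{abstract}

\tableofcontents

\section{Introduction}
In the units of \cite{sandine}, an isothermal self-gravitating gas in $\R^3$ with density $\varrho>0$ and velocity $\bu$ obeys
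\begin{equation}\label{EP}
\partial_t\varrho+\div(\varrho\bu)=0,\qquad
\partial_t\bu+\bu\cdot\nabla\bu+\nabla\log\varrho+2\nabla\Delta^{-1}\varrho=0,
\end{equation}
where $\nabla\Delta^{-1}$ is convolution with $x/(4\pi|x|^3)$. The system has smooth radial self-similar solutions whose density blows up in finite time. Numerically, only one of them, the Larson--Penston solution, is stable in spherical symmetry. This paper asks whether that solution also describes collapse in three dimensions.

Subsection \ref{sub:statement} states the results and reviews earlier work. Subsection \ref{sub:compare} compares the problem with two simpler ones, and Subsection \ref{sub:outline} outlines the proof.

\subsection{Derivation of equations and statement of the theorems}\label{sub:statement}
Given a time $T$ and a point $x_0$, put
\[
s=-\log(T-t),\qquad \y=\frac{x-x_0}{T-t},\qquad y=|\y|,\qquad Z=\big(\log((T-t)^2\varrho),\ \bu\big).
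\]
In these variables \eqref{EP} is autonomous. The pair $Z_0=(\log\rho(y),\bu_0)$ with $\bu_0=(\omega(y)-1)\y$ is a steady state if
\begin{equation}\label{profile}
\rho'=-\frac{2y\omega\rho(\rho-\omega)}{1-y^2\omega^2},\qquad
\omega'=\frac{1-3\omega}{y}+\frac{2y\omega^2(\rho-\omega)}{1-y^2\omega^2}.
\end{equation}
Larson \cite{larson} and Penston \cite{penston} found a solution numerically. The main theorem of Guo--Had\v zi\'c--Jang \cite{ghj} gives a real analytic solution on $[0,\infty)$ with
\begin{equation}\label{GHJ1}
\rho>0,\qquad \tfrac13=\omega(0)\le\omega<1,\qquad \rho\asymp y^{-2}\ \text{ and }\ \omega\to1\ \text{ as }y\to\infty.
\end{equation}
This solution has a single sonic point $y_*\in(2,3)$, at which $y\omega=1$ and
\begin{equation}\label{GHJ2}
\rho=\omega=1/y_*,\qquad \rho'=-1/y_*^2,\qquad \omega'=(y_*-2)/y_*^2 .
\end{equation}
We fix any solution with these properties and call it the Larson--Penston profile. Nothing else about it is assumed.

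Write $Z=Z_0+z$, $z=(\zeta,\bv)$ and $\bV=\omega\y$. Then \eqref{EP} becomes
\begin{equation}\label{pert}
\partial_sz=\A z+\mathcal N(z),
\end{equation}
where
\begin{align*}
\A z&=-\big(\bV\cdot\nabla\zeta+\div\bv+\bv\cdot\nabla\log\rho,\ \ \bV\cdot\nabla\bv+\bv\cdot\nabla\bu_0+\nabla\zeta+2\nabla\Delta^{-1}(\rho\zeta)\big),\\
\mathcal N(z)&=-\big(\bv\cdot\nabla\zeta,\ \ \bv\cdot\nabla\bv+2\nabla\Delta^{-1}(\rho(e^\zeta-1-\zeta))\big).
\end{align*}
An eigenvalue $\lambda$ of $\A$ corresponds to relative growth like $(T-t)^{-\lambda}$. Varying $T$ and $x_0$ gives four eigenfunctions with $\lambda=1$, which are not true instabilities.

\begin{thm}\label{thm1}
There are $\lb>0$ and real analytic functions $\sigma,\psi$ on $[0,\infty)$, with $\sigma=y^2+O(y^4)$, such that the following holds. For every spherical harmonic $Y$ of degree two, $z_Y=(\sigma Y,\nabla(\psi Y))$ is real analytic on $\R^3$ and
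\[
\A z_Y=\lb z_Y,\qquad |\nabla^jz_Y|\lesssim_{j,\mu}\jy^{-j-\mu}\quad\text{for all }j\ge0,\ \mu<\min(\lb,1).
\]
\end{thm}

We denote the five-dimensional space of these \emph{bar modes} by $\B$. The next theorem shows that the nonlinear flow follows them.

\begin{thm}\label{thm2}
Let $Y=(3y_3^2-y^2)/(2y^2)$. There is $\alpha>0$ such that, for each sign, \eqref{EP} has a smooth, irrotational, axisymmetric solution on $(-\infty,-1]\times\R^3$ which satisfies, with $T=0$ and $x_0=0$,
\[
\big|\nabla^j\big(z(s)\mp\alpha e^{\lb s}z_Y\big)\big|\lesssim_j e^{3\lb s/2}\jy^{-j},\qquad s\le0,\ j\ge0 .
\]
Consequently there is $\epsilon_0>0$ with the following property. For all $n$ and $\epsilon>0$ there are smooth irrotational data at $t=-1$, with $|\nabla^jz|\le\epsilon\jy^{-j}$ for $j\le n$, whose solution is smooth up to some time $t_1<0$ and is not spherical at that time: $\varrho(t_1)$ has a unique maximum, it is nondegenerate, and two eigenvalues of the Hessian there have ratio at least $1+\epsilon_0$.
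\end{thm}

The two signs give a prolate and an oblate core. The last conclusion is invariant under all symmetries of \eqref{EP}, so no choice of $T$ or $x_0$ removes it.

Our third result says that the instability is typical. Put
\[
\|z\|_{\mathcal C^n}=\max_{j\le n}\ \sup_{\y}\ \jy^{\,j-\frac1{4n}}|\nabla^jz|.
\]

\begin{defin}
A datum for \eqref{EP} at $t=-1$ is \emph{$(n,\epsilon)$-confined} if there are $T,x_0$ with $|T|+|x_0|\le\epsilon$ and a classical solution on $[-1,T)$ for which $\|z(s)\|_{\mathcal C^n}\le\epsilon$ and $\zeta(s)\le1$ at all times.
\end{defin}

\begin{thm}\label{thm3}
There are $n$ and $\epsilon>0$ such that, for every datum $(\log\varrho,\bu)$, the five-dimensional affine space $(\log\varrho,\bu)+\B$ contains at most one $(n,\epsilon)$-confined datum.
\end{thm}

Thus the confined data have codimension at least five, in the sense in which Christodoulou \cite{chr} uses the term. The same is true within the irrotational class, because the bar modes are irrotational. The norm allows finite mass and energy: changing the tail of the density from $|x|^{-2}$ to $R^2|x|^{-4}$ beyond radius $R$ costs $O(R^{-1/4n})$.

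We now describe earlier work. Hunter \cite{hunter} found further radial profiles numerically, and Sandine \cite{sandine,sandine2} constructed infinitely many of them. Computations indicate that they are all radially unstable \cite{hn,mh}. Guo--Had\v zi\'c--Jang--Schrecker \cite{ghjs} proved that the Larson--Penston solution is nonlinearly stable under radial perturbations, using monotonicity of the profile and interval arithmetic. Theorems \ref{thm2} and \ref{thm3} show that radial symmetry cannot be removed from their result.

Outside spherical symmetry, Hanawa--Nakayama \cite{hn} found a spin-up mode, which reflects conservation of circulation and is absent for irrotational flows. Hanawa--Matsumoto \cite{hm} found the bar mode by numerical integration, with growth rate about $0.354$, and proposed it as a mechanism for the fragmentation of collapsing clouds. See also \cite{hm2,lai}. The prediction in Theorem \ref{thm1} is theirs. We know of no earlier proof, with or without a computer. For the Euler equations without gravity, finite-codimension stability of implosions is proved in \cite{mrrs,cgss}, and \cite{crsand} studies an instability tied to a regularity threshold at the sonic cone. The bar mode is of a different kind, since it is analytic and is driven by gravity.

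We do not compute $\lb$ or classify the unstable spectrum. We also do not determine the fate of a solution after it leaves the neighborhood of $Z_0$.

\subsection{Comparison with the heat equation and with pressureless collapse}\label{sub:compare}
The construction in \cite{sandine} is modeled on the supercritical heat equation studied by Collot--Rapha\"el--Szeftel \cite{crs}. For their profiles the linearized operator is self-adjoint, and there are no unstable modes of degree two or higher. Theorem \ref{thm1} shows that the analogy does not extend to the non-radial spectrum.

At the other extreme, a uniform pressureless ball is unstable to ellipsoidal deformations \cite{lms}. Pressure opposes this effect. To see by how much, insert a traceless linear displacement in the linearized equations and impose them only at the center. This gives
\[
\lambda^2-\tfrac13\lambda-\tfrac49+\tfrac8{15}\rho(0)=0 .
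\]
The pressureless value $\rho(0)=\frac13$ gives a root near $0.71$. For the numerical Larson--Penston value $\rho(0)\approx0.833$, the constant term almost vanishes. We do not use this heuristic, but it explains why the proof has to be quantitative.

\subsection{Proof outline}\label{sub:outline}
For harmonics of degree two, the eigenvalue problem is a fourth order ODE which is singular at $0$, $y_*$ and $\infty$. For each $\lambda\ge0$ it has, up to a factor, exactly one solution $X_\lambda$ that is analytic on $[0,\infty)$. Its gravitational potential grows like a multiple $E(X_\lambda)$ of $y^2$. This growth represents an external tidal field, so $\lambda$ is an eigenvalue when $E(X_\lambda)=0$. A resolvent expansion gives $E(X_\lambda)<0$ for large $\lambda$. The main work is to prove $E(X_0)>0$.

We use the logarithmic derivatives of $\rho$ and $\omega$ as unknowns for the profile. In these variables simple barriers give accurate bounds, such as $2.32\le y_*\le2.37$. A maximum principle on $[0,y_*]$ then places the value of $X_0$ at the sonic point in a cone with three edges. We follow each edge over a short interval beyond $y_*$. From there on, two monotone functionals determine the sign of $E$. All decimal numbers below are exact.

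Section \ref{sec:setup} sets up the equations. Sections \ref{sec:int} and \ref{sec:ext} treat the interior and exterior regions, and Section \ref{sec:proofs} proves the theorems. Sections \ref{sec:defprofile} and \ref{sec:defwindow} contain two deferred proofs.

\section{The profile and the mode equations}\label{sec:setup}
\subsection{Choice of variables}
Let $D=y\partial_y$. A subscript $*$ denotes the value at $y_*$. Define
\begin{gather*}
V=y\omega,\qquad Q=2y^2\rho,\qquad m=-\frac{D\rho}\rho,\qquad a=\frac{D\omega}\omega,\qquad \xi=m-1,\\
G=\frac{1-m}{1-V^2},\qquad H=V^2G,\qquad \delta=1-\frac{2H}m .
\end{gather*}
Then \eqref{profile} and \eqref{GHJ2} give
\begin{equation}\label{alg}
\frac1\omega=3+a-m,\qquad \omega Q=2V^2+(1-V^2)m,\qquad m_*=1,\qquad y_*=2+a_* .
\end{equation}
Since $V'(y_*)>0$, the function $G$ is analytic. Also $G=1-m+H=1-\frac12(1+\delta)m$. Differentiating \eqref{alg} yields
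\begin{equation}\label{bg}
\begin{gathered}
DV=(1+a)V,\qquad DQ=(2-m)Q,\qquad Da=Dm-a(3+a-m),\\
Dm=m(2-m+a)-2aH=m(2-m+a\delta).
\end{gathered}
\end{equation}

\begin{lem}\label{lem:profile}
The profile has the following properties.
\begin{enumerate}[wide]
\item The functions $\rho,\omega$ are even. As $y\to0$, $m=m_1y^2+O(y^4)$ with $m_1>0$, and $a=0.4m+O(y^4)$. For $y>0$,
\[
0<m<2,\qquad 0<a<0.4m,\qquad 0<\delta<0.6,\qquad 0<G<1-m/2 .
\]
The functions $m,\omega,Q$ increase, $m\to2$ at infinity, and $Q/m$ decreases.
\item We have $0.32\le a_*\le0.37$ and $G_*=(1+a_*)/(2+4a_*)$. For $m\le1$ we have $a\ge0.32m$ and $Da\ge m(0.8-0.76m)$.
\item For $m\ge1$ we have $\delta<\frac29$, $a\le\min(0.17+0.2m,\frac12)$, $Dm\le1.09$ and $Da\ge0.123-0.178\xi-0.84\xi^2$.
\item For $0<m\le1.44$ we have $-Dm<DG<0$.
\item The functions $Q$ and $y(\omega-1)$ are analytic in $1/y$ near $y=\infty$.
\end{enumerate}
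\end{lem}
The proof is in Section \ref{sec:defprofile}. Monotonicity properties of the profile are also central to \cite{ghjs}.

\subsection{Derivation of the mode equations}
Let $\lambda\ge0$ and $z=(\sigma Y,\nabla(\psi Y))$, and let $\phi Y$ be the perturbation of the gravitational potential. The equation $\A z=\lambda z$ becomes
\begin{equation}\label{mode}
\begin{gathered}
y^2(\lambda+\omega D)\sigma+\big(D^2+(1-m)D-6\big)\psi=0,\\
\phi=(1-\lambda)\psi-\omega D\psi-\sigma,\qquad (D^2+D-6)\phi=Q\sigma,
\end{gathered}
\end{equation}
together with the condition that $\phi$ contains no growing harmonic $y^2$. Put
\[
\Lambda=\lambda/\omega,\qquad p=D\psi,\qquad J=y^2(\lambda+\omega D)\sigma,\qquad X=(\sigma,J,\psi,p).
\]
The first equation of \eqref{mode} and these definitions read
\begin{equation}\label{sys1}
D\sigma=\frac{\omega}{V^2}J-\Lambda\sigma,\qquad D\psi=p,\qquad Dp=\xi p+6\psi-J .
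\end{equation}
With $c_1=1-V^{-2}$, the second equation then gives
\[
D\phi=\omega c_1J+\Lambda\sigma+\omega(4-2m-\Lambda)p-6\omega\psi .
\]
We differentiate once more, using \eqref{alg} and \eqref{bg}. The third equation becomes
\begin{equation}\label{sys2}
c_1DJ+c_0J=S:=k\psi+(\Lambda m-\gamma)p-q\sigma,
\end{equation}
where
\begin{gather*}
k=6(2a+m),\qquad \gamma=4aG,\qquad q=\frac{6-Q-\Lambda(\Lambda+a-1)}\omega,\\
c_0=\Lambda+a+2m-3+\frac{1+a+\Lambda}{V^2}.
\end{gather*}
So \eqref{mode} is equivalent to \eqref{sys1}--\eqref{sys2}, and ``solution'' will refer to this system. In terms of $\sigma$, equation \eqref{sys2} is
\begin{equation}\label{second}
(1-V^2)D^2\sigma+\big(1-V^2(2\Lambda+2a+2m-1)\big)D\sigma=\tilde q\sigma-\omega K,
\end{equation}
with $K=k\psi+(\Lambda m-\gamma)p$ and $\tilde q=6-Q+V^2\Lambda(\Lambda+a+2m-1)$.

The Poisson equation factors. The quantities
\begin{equation}\label{ITheta}
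\begin{aligned}
I&:=D\phi-2\phi=(V^2-1)D\sigma+(2+V^2\Lambda)\sigma+\omega(6-2m-\Lambda)p-(2-2\lambda+6\omega)\psi,\\
\Theta&:=D\phi+3\phi=\omega c_1J+(\Lambda-3)\sigma-\omega(2m-1+\Lambda)p-(6\omega+3\lambda-3)\psi
\end{aligned}
\end{equation}
satisfy
\begin{equation}\label{factor}
D(y^3I)=y^3Q\sigma,\qquad D(y^{-2}\Theta)=y^{-2}Q\sigma .
\end{equation}

\begin{lem}\label{lem:ode}
Let $\lambda\ge0$. All objects below depend continuously on $\lambda$.
\begin{enumerate}[wide]
\item The solutions with $\sigma,\psi$ bounded near $0$ form a two-dimensional space. They are even and analytic, and are determined by the coefficients in $\sigma=gy^2+O(y^4)$, $\psi=fy^2+O(y^4)$.
\item The solutions analytic near $y_*$ form a three-dimensional space, parametrized by $(\sigma,\psi,p)(y_*)$. Any other solution on one side of $y_*$ has $|J|\to\infty$ at $y_*$.
\item For a solution on $(y_*,\infty)$ the limit $E(X)=\lim_{y\to\infty}y^{-2}\Theta$ exists, and
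\[
y^{-2}\phi\to\frac E5,\qquad y^{-2}\psi\to-\frac{E}{5(1+\lambda)},\qquad \sigma=o(y),\qquad p=O(y^2).
\]
If $E=0$, then $\sigma$, $\psi/y$, $\phi/y$ and all their $D$-derivatives are $O(y^{-\mu})$ for every $\mu<\min(\lambda,1)$.
\end{enumerate}
\end{lem}
\begin{proof}
Near $0$, both $\sigma$ and $\psi$ solve $(D^2+D-6)u=0$ up to terms whose coefficients are analytic in $y^2$ and vanish at $0$. The exponents are $2$ and $-3$, and the Frobenius method gives (a).

At $y_*$ the system has a simple pole, which occurs only in the equation for $J$. The exponents are $0,0,0$ and $-c_0/Dc_1=-(\Lambda_*+a_*)/(1+a_*)<0$. None is a positive integer, so the Frobenius method gives (b).

For (c), let $F=(\sigma,\psi/y,\phi/y,\Theta/y)$. By \eqref{mode}--\eqref{factor} and Lemma \ref{lem:profile}(e),
\[
DF=(-\lambda F_1,\ -\lambda F_2-F_3,\ -4F_3+F_4,\ F_4)+O(y^{-1})F .
\]
The constant matrix has eigenvalues $-\lambda,-\lambda,-4,1$, and the error is integrable in $\log y$. By variation of constants, $F/y$ converges to a multiple of the eigenvector for $1$, locally uniformly in $\lambda$. The solutions with limit zero form the three-dimensional family that is $O(y^{-\mu})$; see \cite[Chapter X]{hartman}. The derivative bounds follow from the equation.
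\end{proof}

\section{Solving the mode equations on $[0,y_*]$}\label{sec:int}
On this interval Lemma \ref{lem:profile} gives
\begin{equation}\label{intbounds}
m\le1,\qquad \tfrac13\le\omega\le\tfrac1{2.32},\qquad 2y_*m\le Q\le2y_*\le4.74,\qquad \gamma\le1.6m(1-\tfrac m2)\le0.8 .
\end{equation}

\subsection{The analytic solution}
\begin{lem}\label{lem:unique}
Let $\lambda\ge0$, and let $X^\sharp$ be the solution with $(g,f)=(0,1)$. Then $D\sigma^\sharp<0$ on $(0,y_*)$, and $X^\sharp$ is not analytic at $y_*$. Hence there is exactly one solution $X_\lambda$ that is analytic on $[0,\infty)$ and has $g=1$. It depends continuously on $\lambda$.
\end{lem}
\begin{proof}
We drop the superscript. Near $0$ we have $K\sim(7.6+6\lambda)m_1y^4$. By \eqref{second}, $\sigma$ is a negative multiple of $y^4$ to leading order.

Suppose that $D\sigma<0$ on $(0,y_1)$, and that either $y_1<y_*$ and $D\sigma(y_1)=0$, or $y_1=y_*$ and $X$ is analytic there. On $(0,y_1]$ we have $\sigma<0$ and $J\le0$. Hence $\psi,p>0$ by \eqref{sys1}, and $I<0$ by \eqref{factor}.

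We claim that $\omega K>-0.72|\sigma|$ at $y_1$. This is clear if $\Lambda m\ge\gamma$. Otherwise $\Lambda<1.6$, and
\[
r:=\frac{\gamma-\Lambda m}{6-2m-\Lambda}\le\frac\gamma{6-2m}\le\min(0.2,\,0.4m).
\]
The first term of $I$ in \eqref{ITheta} vanishes at $y_1$. So $I<0$ gives
\[
\omega(\gamma-\Lambda m)p\le r\big((2+6\omega)\psi+3.6|\sigma|\big)\le2m\psi+0.72|\sigma| .
\]
Since $\omega k>2m$, the claim follows.

Now $\tilde q\ge6-4.74-\frac14>1$, so the right side of \eqref{second} is negative at $y_1$. If $y_1<y_*$, the left side is $(1-V^2)D^2\sigma\ge0$. If $y_1=y_*$, it is $-2(\Lambda+a)D\sigma\ge0$. Both cases are impossible, which proves the first assertion.

The spaces in Lemma \ref{lem:ode}(a) and (b) have dimensions two and three inside a four-dimensional space. The first is not contained in the second, so they meet transversally in a line. This line does not contain $X^\sharp$, so $g\ne0$ on it away from the origin.
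\end{proof}

\subsection{A maximum principle at $\lambda=0$}
From here to the end of Section \ref{sec:ext} we take $\lambda=0$.

\begin{lem}\label{lem:cone}
The solution $X_0$ has $J>0$ on $(0,y_*]$. At $y_*$ it satisfies $\psi>0$ and
\begin{equation}\label{cone}
J\ge0,\qquad 2p+y_*\sigma\ge(y_*+3)\psi,\qquad p\le2.4\psi .
\end{equation}
\end{lem}
\begin{proof}
\emph{Step 1: reduction to a point of tangency.}
The ratio $J/|J^\sharp|$ tends to $+\infty$ at $0$ and to $0$ at $y_*$. If $J\le0$ somewhere in $(0,y_*)$, this ratio attains a minimum $-r\le0$ at some $y_1\in(0,y_*)$. We then replace $X_0$ by $X_0-rX^\sharp$. If instead $J>0$ on $(0,y_*)$ and $J(y_*)=0$, we take $y_1=y_*$.

In both cases we have a solution with $g=1$, $J\ge0$ on $(0,y_*)$ and $J(y_1)=0$. So $\sigma>0$ and $I>0$ at $y_1$. We also have
\begin{equation}\label{tangent}
S=0\quad\text{and}\quad DS\le0\qquad\text{at }y_1 .
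\end{equation}
Indeed, if $y_1<y_*$, then $DJ=0$ and $DS=c_1D^2J$ with $c_1<0$. If $y_1=y_*$, then $DS=(Dc_1+c_0)DJ$ with $DJ\le0$.

\emph{Step 2: tangency is impossible.}
At $y_1$ we have $DS=C_0\psi+C_1p+C_2\sigma$, where
\[
C_0=Dk-6\gamma,\qquad C_1=k-4G\,Da-4a\,DG+(1-m)\gamma,\qquad C_2=\frac{(2-m)Q}\omega+aq .
\]
By \eqref{intbounds}, $q\ge(6-2y_*)y_*\ge2.98$ and $C_2\ge2y_*^2m\ge10.7m$. Lemma \ref{lem:profile} gives $0<Da<Dm\le m(2-0.76m)$ and $9.84m\le k\le\min(10.8m,10.44)$. Therefore
\begin{gather*}
C_0\ge6m(3.6-2.52m)-9.6m(1-\tfrac m2)>0,\\
0<k-8m\le C_1\le10.8m+1.6m\big(m(2-0.76m)+(1-m)(1-\tfrac m2)\big)\le12.8m .
\end{gather*}

Since $S=0$, we have $k\psi=q\sigma+\gamma p$. If $p\ge0$, then $\psi>0$ and $DS>0$. If $p<0$, we eliminate $\psi$ from $I>0$ and obtain
\[
\Big(\omega(6-2m)-(2+6\omega)\frac\gamma k\Big)|p|<\Big(2-(2+6\omega)\frac qk\Big)\sigma\le0.86\,\sigma .
\]
Here $\omega(6-2m)\ge\frac{6-2m}{3-0.6m}\ge2-\frac m3$ and $(2+6\omega)\frac\gamma k\le4.59\cdot\frac4{27}G\le0.68(1-\frac m2)$. So the coefficient of $|p|$ is at least $1.32$, and $|p|\le\frac23\sigma$. It follows that $\psi>0$ and $DS\ge(10.7-8.6)m\sigma>0$. This contradicts \eqref{tangent}, so $J>0$ on $(0,y_*]$.

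\emph{Step 3: the inequalities at $y_*$.}
The second inequality in \eqref{cone} is $I(y_*)\ge0$. For the third, let $\eta\sim y^2$ solve $D^2\eta=\xi D\eta+6\eta$. Then $b=D\eta/\eta$ is positive, $b(0)=2$, and $Db=6+\xi b-b^2$. Wherever $b\ge2+0.4m$,
\[
D(b-0.4m)\le-0.8m+0.64m^2<0 .
\]
Hence $b<2+0.4m$ on $(0,y_*]$. Also $D\big(\rho y(\psi D\eta-\eta p)\big)=\rho y\eta J>0$, so $p\le b\psi$.

It remains to show $\psi(y_*)>0$. Otherwise $p\le0$ at $y_*$, and $S=c_0J>0$ gives $0.8|p|>2.98\sigma+9.84|\psi|$. This is incompatible with $2|p|\le y_*\sigma+(y_*+3)|\psi|$.
\end{proof}

\section{Solving the mode equations on $[y_*,\infty)$}\label{sec:ext}
\subsection{Two functionals}
Let $\tau=\log(y/y_*)$, so that $D=\partial_\tau$. We now regard all functions as functions of $\tau$. Define
\[
\kappa(\tau)=\int_0^\infty Q(\tau+r)e^{-2r}\,dr=Q(\tau)\int_0^\infty\exp\Big(-\int_\tau^{\tau+r}m\Big)dr .
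\]
Then $\kappa$ increases, $D\kappa=2\kappa-Q$ and $m\le Q/\kappa\le2$.

By Lemma \ref{lem:profile}, $m(2-m)\le Dm\le m(\frac{19}9-m)$. The lower bound gives $\xi\ge\tanh\tau$ and $Q\le2Q_*/(1+e^{-2\tau})$. The upper bound gives $\exp(-\int_0^rm)\ge19/(10+9e^{19r/9})$. Integrating, we get
\begin{equation}\label{kappa}
\kappa\le4.74\,e^{2\tau}\log(1+e^{-2\tau}),\qquad \kappa\ge\kappa_*\ge4.64\cdot\tfrac9{10}\log\tfrac{19}9>3.12 .
\end{equation}

Put $\Omega=\kappa\omega/(V^2y^2)$ and $c=1/\omega+Q/\kappa$, so that $D\Omega=-(c+\xi)\Omega$. Define
\[
\E_-=y^{-2}(\Theta+\kappa\sigma),\qquad \E_+=\E_-+\Omega(p+c\psi).
\]
By Lemma \ref{lem:ode}(c), both tend to $E(X)$ at infinity. By \eqref{sys1} and \eqref{factor},
\begin{equation}\label{monotone}
D\E_-=\Omega J,\qquad D\E_+=-\Omega\,(c^2+\xi c-6-Dc)\,\psi .
\end{equation}
We have $c\ge3$ and $Dc\le\frac Q\kappa(\frac Q\kappa-m)\le2$. So $\E_-$ increases where $J>0$, and $\E_+$ decreases where $\psi>0$. Explicitly,
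\begin{equation}\label{Eplus}
y^2\E_+=\omega c_1J+(\kappa-3)\sigma-\omega\Big(2m-1-\frac\kappa{V^2}\Big)p+\omega\Big(\frac{c\kappa}{V^2}+\frac3\omega-6\Big)\psi .
\end{equation}

\subsection{The region next to the sonic point}
\begin{lem}\label{lem:window}
We have $Q\ge6$ for $\tau\ge0.31$, and $V^2\ge e^{2.64\tau}$ for $0\le\tau\le0.4$. Let $X\ne0$ be analytic at $y_*$ and satisfy \eqref{cone} there. Then at $\tau=0.4$,
\[
\sigma>0,\qquad J>0,\qquad \psi>0,\qquad p\le3\psi,\qquad \E_->0 .
\]
\end{lem}
The proof is in Section \ref{sec:defwindow}.

\subsection{The sign of the tidal coefficient}
If $J$ stayed positive, \eqref{monotone} would now give $E(X_0)>0$. But $E>0$ forces $\psi$ to change sign, after which we lose control of $J$. We therefore compare $X_0$ with a solution that has $E<0$.

\begin{lem}\label{lem:sign}
We have $E(X_0)>0$.
\end{lem}
\begin{proof}
We work on $\tau\ge0.4$. There $m\ge1+\tanh0.4>1.379$, $q\le0$ and $k/\gamma\ge6.75/G>17$. With $P=17\psi-p$,
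\begin{gather*}
DP=-(17-\xi)P+(283-17\xi)\psi+J,\qquad D\sigma=\omega V^{-2}J,\\
c_1DJ+c_0J=(k-17\gamma)\psi+\gamma P-q\sigma .
\end{gather*}
This is a cooperative system for $(P,\sigma,J)$, forced positively by $\psi$. It has the following consequence.
\begin{itemize}
\item[$(*)$] If $P,\sigma,J\ge0$ and $\psi>0$ at $\tau=0.4$, then $\sigma,J>0$ afterwards, up to and including the first zero of $\psi$.
\end{itemize}

Let $X^\flat$ be the solution with $(\sigma,J,\psi,p)=(0,0,1,17)$ at $\tau=0.4$. The ratio $\kappa/V^2$ decreases, and by \eqref{kappa} it is at most $4.74e^{-0.256}\log(1+e^{-0.8})<1.37$ at $\tau=0.4$. Hence
\[
2m-1-\kappa/V^2>0.38\qquad\text{for }\tau\ge0.4 .
\]
At $\tau=0.4$ we also have $1/\omega\le3.17-0.8m<2.07$ and $c<4.07$. By \eqref{Eplus},
\[
y^2\E_+/\omega<-17\cdot0.38+4.07\cdot1.37+0.21<0
\]
for $X^\flat$ at this point. At a first zero of $\psi^\flat$ we would have $p\le0$ and, by $(*)$, $\sigma,J>0$. Then \eqref{Eplus} would give $\E_+>0$, contradicting \eqref{monotone}. So $\psi^\flat>0$ throughout and $E(X^\flat)<0$.

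Suppose that $E(X_0)\le0$, and write $X_0=(\sigma,J,\psi,p)$. Lemmas \ref{lem:cone} and \ref{lem:window} show that $(*)$ applies to $X_0+rX^\flat$ for every $r\ge0$. The ratio $\psi/\psi^\flat$ is positive at $\tau=0.4$ and tends to $E(X_0)/E(X^\flat)\ge0$. If it were not everywhere positive, it would attain a minimum $-r\le0$. The $\psi$-component of $X_0+rX^\flat$ would then be nonnegative and would vanish somewhere. At its first zero we would have $p=0$ and $D^2\psi=-J<0$, which is impossible.

So $\psi>0$, and $J>0$ by $(*)$. Now \eqref{monotone} gives $E(X_0)\ge\E_-|_{\tau=0.4}>0$, a contradiction.
\end{proof}

\section{Proof of the theorems}\label{sec:proofs}
\subsection{Properties of the linearized operator}
Let $\mathcal H^n_\beta$ be the Hilbert space with norm
\[
\|z\|_{n,\beta}^2=\sum_{j\le n}\int_{\R^3}\jy^{2j-2\beta-3}|\nabla^jz|^2\,d\y .
\]
Its elements satisfy $|\nabla^jz|\lesssim\jy^{\beta-j}$ for $j\le n-2$. For $|\beta|<1$ and $n\ge1$,
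\begin{equation}\label{poisson}
\|\nabla\Delta^{-1}(\rho\zeta)\|_{n,\beta-1}\lesssim\|\zeta\|_{n-1,\beta}.
\end{equation}
Indeed, $\jy^{1-2\beta}$ is an $A_2$ weight, so the Calder\'on--Zygmund inequality bounds the first derivatives. Hardy's inequality bounds the function itself. Interior elliptic estimates on dyadic annuli bound the higher derivatives.

The next lemma uses the damping gained by differentiating many times, as in \cite{mrrs,cgss,ghjs}.

\begin{lem}\label{lem:semigroup}
Let $|\beta|<1$, $\eta>0$ and $\beta'=(1+\beta)/2$. There is $n_0\ge5$ such that for each $n\ge n_0$ the following hold.
\begin{enumerate}[wide]
\item The operator $\A$ generates a $C_0$-semigroup on $\mathcal H^n_\beta$. In an equivalent Hilbert norm,
\[
\operatorname{Re}\langle\A z,z\rangle\le(\eta-\beta)\|z\|^2+C\|z\|\,\|z\|_{n-1,\beta'} .
\]
\item The essential growth bound of the semigroup is at most $2\eta-\beta$. So for each $\mu>2\eta-\beta$, the spectrum in $\operatorname{Re}\lambda\ge\mu$ consists of finitely many eigenvalues of finite multiplicity, and the semigroup is $O(e^{\mu s})$ on the complementary subspace. The generalized eigenspaces do not depend on $n$.
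\end{enumerate}
\end{lem}
\begin{proof}
The local part of $\A$ is symmetric hyperbolic with Lipschitz coefficients. It generates a semigroup for which $C_c^\infty$ is a core. The nonlocal part is bounded by \eqref{poisson}. We use the norm
\[
\|z\|^2=\int(R^2+y^2)^{n-\beta-3/2}|\nabla^nz|^2+\int\jy^{-2\beta-3}|z|^2,
\]
with $R$ to be chosen. By Lemma \ref{lem:profile}(e), $|\nabla^j\bu_0|+|\nabla^j\log\rho|\lesssim\jy^{-j}$ for $j\ge1$, and $a+|1-\omega|\lesssim\jy^{-1}$.

The matrix $\nabla\bV$ is symmetric with eigenvalues $\omega,\omega,(1+a)\omega$, all at least $\omega$. Apply $\nabla^n$ to $\A z$ and integrate by parts. The terms of top order contribute the weighted integral of $|\nabla^nz|^2$ against a factor which is at most
\[
-\omega\beta-\omega\big(n-\beta-\tfrac32\big)\frac{R^2}{R^2+y^2}+\frac{C_0}{\jy}+\frac nR ,
\]
where $C_0$ does not depend on $n$ or $R$. Choose $R_0$ so that $C_0/\jy+1-\omega\le\eta/2$ for $y\ge R_0$. Then choose $n_0\ge6C_0+15$ and $R\ge\max(R_0,2n/\eta)$. The factor is then at most $\eta-\beta$ everywhere.

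The other commutator terms involve fewer than $n$ derivatives and gain a factor $\jy^{-1}$. The second integral in the norm gives the factor $-\beta+O(\jy^{-1})$. The nonlocal term is controlled by \eqref{poisson} with $\beta'$ in place of $\beta$. This proves (a).

The embedding $\mathcal H^n_\beta\subset\mathcal H^{n-1}_{\beta'}$ is compact. So there is an orthogonal projection $\Pi$ of finite rank with $C\|z\|\|z\|_{n-1,\beta'}\le\eta\|z\|^2+C'\|\Pi z\|^2$. The semigroup of $\A-C'\Pi$ is thus bounded by $e^{(2\eta-\beta)s}$, and (b) follows from \cite[Sections IV.2 and V.3]{en}. The resolvents for different $n$ agree by analytic continuation. The spectral projections have finite rank, so by density their ranges agree.
\end{proof}

\subsection{Existence of the bar mode}
\begin{proof}[Proof of Theorem \ref{thm1}]
We first show that $E(X_\lambda)<0$ for large $\lambda$. Work in $\mathcal H^{n_0}_{1/2}$. The closed subspace of functions of the form $(\sigma Y,\nabla(\psi Y))$ is invariant under the semigroup. Put
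\[
z_1=\big(0,\nabla(y^2Y)\big),\qquad z_2=\big(2mY,\ \nabla(2(1-\omega)y^2Y)\big).
\]
Then $z_2\in\mathcal H^{n_0}_{1/2}$, and a direct computation gives $\A z_1=-z_1+z_2$. For large $\lambda$, the function
\[
z=(\lambda+1)^{-1}\big(z_1+(\lambda-\A)^{-1}z_2\big)
\]
is $C^2$ and satisfies $(\lambda-\A)z=z_1$. It therefore solves \eqref{mode} with $\phi=-y^2+o(y^2)$, which means $E=-5$. It is analytic on $[0,\infty)$ by Lemma \ref{lem:ode}.

Since $\lambda(\lambda-\A)^{-1}z_2\to z_2$ in $C^2_{\mathrm{loc}}$, its coefficient $g$ equals $\lambda^{-2}(2m_1+o(1))$, which is positive. By Lemma \ref{lem:unique} this solution is $gX_\lambda$. Hence $E(X_\lambda)<0$.

By Lemma \ref{lem:sign} and continuity, $E(X_{\lb})=0$ for some $\lb>0$. Lemma \ref{lem:ode} gives the analyticity and decay of $z_Y$. Finally, $\nabla(\phi Y)-2\nabla\Delta^{-1}(\rho\sigma Y)$ is harmonic and tends to zero at infinity, so it vanishes. Thus $\A z_Y=\lb z_Y$.
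\end{proof}

\subsection{Solutions leaving the Larson--Penston profile}
\begin{proof}[Proof of Theorem \ref{thm2}]
We use a high order approximate solution, following Grenier \cite{grenier}. Take $\beta=-\frac14\min(\lb,1)$ and $\eta=|\beta|/2$, so that $2\eta-\beta<\lb$. Write $\|\cdot\|_n=\|\cdot\|_{n,\beta}$. We work in the closed subspace of perturbations that are irrotational, axisymmetric and invariant under $\y\mapsto-\y$. It contains $z_Y$ and is preserved by the semigroup and by $\mathcal N$.

Since $\beta<0$, the space $\mathcal H^n_\beta$ is an algebra. By \eqref{poisson}, $\mathcal N\colon\mathcal H^{n+1}_\beta\to\mathcal H^n_\beta$ is analytic and vanishes to second order. The usual theory of symmetric hyperbolic systems gives local existence for \eqref{pert} in $\mathcal H^n_\beta$, persistence of regularity, and the following estimate. Suppose $z$ solves \eqref{pert} and $\tilde z$ solves it up to an error $r$. If $\|\tilde z\|_{n+1}\le1$ and $\|z-\tilde z\|_n\le1$, then in the norm of Lemma \ref{lem:semigroup},
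\begin{equation}\label{energy}
\partial_s\|z-\tilde z\|_n\le C_n\big(\|z-\tilde z\|_n+\|r\|_n\big).
\end{equation}

We look for $z_N=\sum_{j=1}^Ne^{j\lb s}P_j(s)$, where $P_1=\pm z_Y$ and each $P_j$ is a polynomial in $s$ with coefficients in $\bigcap_n\mathcal H^n_\beta$. Expanding $\mathcal N$ leads to
\[
(\partial_s+j\lb-\A)P_j=F_j,
\]
where $F_j$ is a polynomial of the same kind, determined by $P_1,\dots,P_{j-1}$. By Lemma \ref{lem:semigroup}(b), $j\lb-\A$ is nilpotent on a finite-dimensional subspace and invertible on an invariant complement. On each of these the equation has a polynomial solution. The error of $z_N$ is then $O(e^{(N+1/2)\lb s})$ in every norm as $s\to-\infty$.

Fix $n>n_0$, and choose $N$ with $N\lb>C_n+C_{n-1}$. Let $z^{(i)}$ solve \eqref{pert} with $z^{(i)}(-i)=z_N(-i)$. By \eqref{energy} there is $s_n$, independent of $i$, such that
\begin{equation}\label{close}
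\|z^{(i)}(s)-z_N(s)\|_n\le Ce^{(N+1/2)\lb s},\qquad -i\le s\le s_n .
\end{equation}
Applying \eqref{energy} with $n-1$ shows that $z^{(i)}$ converges to a solution $z$ on $(-\infty,s_n]$ which obeys \eqref{close}. The same estimate shows that only one solution obeys \eqref{close}. So $z$ does not depend on $n$ or $N$, and it is smooth. Moreover $z=\pm e^{\lb s}z_Y+O(e^{3\lb s/2})$ in every norm. A translation in $s$ gives the first assertion, with $\alpha$ as small as we wish.

The function $\rho$ has a unique maximum, at $0$, and it is nondegenerate. For small $\alpha$ the same is true of $\rho e^{\zeta(0)}$, by symmetry. The Hessian of its logarithm at $0$ is
\[
-m_1\,\mathrm{Id}\pm\alpha\operatorname{diag}(-1,-1,2)+O(\alpha^{3/2}).
\]
Fixing $\alpha$ determines $\epsilon_0$. Now take $z(s_0)$, with $s_0$ very negative, as the perturbation at $t=-1$. Since \eqref{pert} is autonomous, the solution reaches $z(0)$ at $t_1=-e^{s_0}$.
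\end{proof}

\subsection{The codimension of the confined data}
\begin{proof}[Proof of Theorem \ref{thm3}]
Take $\beta=\frac12$, $\eta=\frac18$ and $n=n_0+2$, and write $\|\cdot\|_j=\|\cdot\|_{j,1/2}$. Choose $\mu\in(0,\min(\lb,1))$ so that no eigenvalue has real part $\mu$. Let $P$ be the spectral projection of $\A$ onto $\operatorname{Re}\lambda>\mu$. For some $\nu>0$ and all $s\ge0$,
\[
\|e^{s\A}(1-P)\|\lesssim e^{(\mu-\nu)s},\qquad \|e^{-s\A}P\|\lesssim e^{-(\mu+\nu)s}\qquad\text{on }\mathcal H^{n-2}_{1/2}.
\]

Let $Z^1,Z^2$ be confined data with $h=Z^1-Z^2\in\B$. Denote their parameters by $\pi^i=(T^i,x_0^i)$ and their perturbations by $z^i(s)$, with $s$ shifted to start at $0$. The difference $d=z^1-z^2=(d_\zeta,d_{\bv})$ is bounded in $\mathcal H^n_{1/2}$. It solves $\partial_sd=\A d+\mathcal Rd$, where
\begin{gather*}
\mathcal Rd=-\bv^1\cdot\nabla d-d_{\bv}\cdot\nabla z^2-\big(0,\ 2\nabla\Delta^{-1}(\rho Md_\zeta)\big),\\
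M=\int_0^1\big(e^{r\zeta^1+(1-r)\zeta^2}-1\big)\,dr .
\end{gather*}
Confinement gives $|\nabla^jM|\lesssim\epsilon\jy^{1/4-j}$ for $j\le n$. Using \eqref{poisson} with $\beta=\frac34$, we obtain $\|\mathcal Rd\|_{n-2}\lesssim\epsilon\|d\|_{n-1}$. After one integration by parts we also obtain $\operatorname{Re}\langle\mathcal Rd,d\rangle_{n-1}\lesssim\epsilon\|d\|_{n-1}^2$. For small $\epsilon$, Lemma \ref{lem:semigroup}(a) then gives
\begin{equation}\label{top}
\partial_s\|d\|_{n-1}\le C\|d\|_{n-2}.
\end{equation}

Because $d$ is bounded, Duhamel's formula takes the form
\[
d(s)=e^{s\A}(1-P)d(0)+\int_0^se^{(s-r)\A}(1-P)\mathcal Rd\,dr-\int_s^\infty e^{(s-r)\A}P\,\mathcal Rd\,dr .
\]
Let $L=\sup_se^{-\mu s}\|d(s)\|_{n-1}$. The formula gives $e^{-\mu s}\|d(s)\|_{n-2}\lesssim\|d(0)\|_{n-1}+\epsilon L$. By \eqref{top}, $L\lesssim\|d(0)\|_{n-1}+\epsilon L$, so $L\lesssim\|d(0)\|_{n-1}$. Applying $P$ to the formula at $s=0$, we conclude that
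\begin{equation}\label{conecond}
\|Pd(0)\|_{n-2}\lesssim\epsilon\,\|d(0)\|_{n-1}.
\end{equation}

It remains to compute $d(0)$. We have $z^i(0)=S_{\pi^i}Z^i-Z_0$, where
\[
S_{(T,x_0)}Z(\y)=Z(x_0+(1+T)\y)+(2\log(1+T),\,0).
\]
The derivative of $S_\pi Z_0$ at $\pi=0$ is
\[
\ell(\pi)=T\big(\y\cdot\nabla Z_0+(2,0)\big)+x_0\cdot\nabla Z_0,
\]
and $\A\ell(\pi)=\ell(\pi)$. Put $\tilde h=h+\ell(\pi^1-\pi^2)$, so that $P\tilde h=\tilde h$. Under rotations, the terms of $\tilde h$ transform as harmonics of degrees $2$, $0$ and $1$. Hence every norm of $\tilde h$ is comparable to $|h|+|\pi^1-\pi^2|$.

Since $|\pi^i|\le\epsilon$ and $\|Z^2-Z_0\|_{\mathcal C^n}\lesssim\epsilon$, the mean value theorem gives
\[
d(0)=(S_{\pi^1}Z^1-S_{\pi^1}Z^2)+(S_{\pi^1}Z^2-S_{\pi^2}Z^2)=\tilde h+O(\epsilon|\tilde h|)\qquad\text{in }\mathcal H^{n-1}_{1/2}.
\]
Now \eqref{conecond} reads $|\tilde h|\lesssim\epsilon|\tilde h|$. For small $\epsilon$ this forces $\tilde h=0$, and so $h=0$.
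\end{proof}

\section{Deferred proof from Section \ref{sec:setup}}\label{sec:defprofile}
\begin{proof}[Proof of Lemma \ref{lem:profile}]
\emph{Step 1: signs.}
The Taylor series at $0$ is determined by $\rho(0)$, so it is even. It gives $m_1=\frac23(\rho(0)-\frac13)$ and $a=0.4m+O(y^4)$. The case $m_1<0$ contradicts $\omega\ge\frac13$. The case $m_1=0$ gives $\rho\equiv\omega\equiv\frac13$, which contradicts \eqref{GHJ1}. So $m_1>0$.

At a zero of $\rho-\omega$ in $(0,y_*)$ we would have $(\rho-\omega)'=(3\omega-1)/y>0$, since the constant solution is excluded. So there is no first zero, and $m>0$ on $(0,y_*)$.

At $y_*$, l'H\^opital's rule gives $Dm=2(1+a)G$. With \eqref{bg} this yields the formula for $G_*$, and $Dm>0$ at $y_*$. At any other point with $m=1$ we would have $H=0$ and $Dm=1+a=1/\omega-1>0$. So $m-1$ has only upward zeros, and $y_*$ is the only one. Hence $G>0$.

Where $m=2$ we would have $a=1/\omega-1>0$ and $H>1$, so $Dm<0$. Thus $m<2$. Where $a=0$ we would have $Da=m(2-m)>0$. Thus $a>0$.

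\emph{Step 2: barriers.}
From $H=V^2G$ and $G=1-m+H$ we get
\begin{equation}\label{GH}
(1-m)DG=G\big(2(1+a)H-Dm\big),\qquad (1-m)DH=H\big(2(1+a)G-Dm\big).
\end{equation}
The second identity is equivalent to
\begin{equation}\label{delta}
(m-1)D\delta=(1-\delta)\big(a(2-m)-\delta(m+a+am)\big).
\end{equation}
Here $\delta<1$ and $\delta_*=a_*/(1+2a_*)$. Moving away from $y_*$ in either direction, $\delta$ changes with the sign of the right side of \eqref{delta}. That side is positive at $\delta=0$, so $\delta>0$. The monotonicity statements in (a), and $m\to2$, now follow from \eqref{bg}.

For $0\le\theta\le0.08$ let $F_\theta=a-0.4m+\theta m^2$. Then
\[
DF_\theta=(0.6+2\theta m)\,m(2-m+a\delta)-a(3+a-m).
\]
Where $F_\theta=0$, this equals
\begin{equation}\label{barrier}
m^2\big(7\theta-0.36-2.2\theta m-\theta^2m^2+\delta(0.6+2\theta m)(0.4-\theta m)\big).
\end{equation}
For $m\le1$ the expression for $DF_\theta$ decreases in $a$, and $F_\theta(0)=0$. So if \eqref{barrier} has a fixed sign on $(0,y_*]$, then $F_\theta$ has the same sign there.

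For $\theta=0$, \eqref{barrier} is negative for all $m$, so $a<0.4m$ everywhere. The right side of \eqref{delta} is then negative at $\delta=0.6$, so $\delta<0.6$. For $m\le1$, \eqref{barrier} is now negative when $\theta=0.03$ and positive when $\theta=0.08$. Hence
\[
0.4m-0.08m^2\le a\le0.4m-0.03m^2\qquad(m\le1).
\]
Together with $Da\ge m(2-m)-0.4m(3-0.6m)$, this proves (a) and (b).

Now let $m\ge1$. We have $\delta_*<\frac29$. At $\delta=\frac29$ the last factor in \eqref{delta} is at most $(5a-2m)/9<0$. So $\delta<\frac29$. Where $a=0.17+0.2m$,
\[
D(a-0.2m)\le-0.604m^2+1.133m-0.538<0 .
\]
Where $a=\frac12$, we have $Da\le-m^2+\frac{47}{18}m-\frac74<0$. This gives both upper bounds for $a$. Inserting $a\le0.17+0.2m$ in \eqref{bg} gives the rest of (c).

\emph{Step 3: the derivative of $G$.}
Let $m\le1.44$. By (b) and (c), $|Da|<Dm$. Let $N_1$ and $N_2$ be the two factors in parentheses on the right sides of \eqref{GH}. Both vanish at $y_*$. Put $h=H/m\in(\frac15,\frac12)$. Using $DH=DG+Dm$, we compute
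\begin{align*}
D(N_1/m)&=\frac{2(1+2a)}m\big(DG+(1-h)Dm\big)+(4h-1)Da+Dm,\\
DN_2&=(2+4a)DH+(2-m-2\delta m)Da-(4+3a-2m)Dm .
\end{align*}

Suppose $N_1=0$ and $DN_1\le0$ at some point. Then $DG\ge0$ there by \eqref{GH}, using l'H\^opital's rule if the point is $y_*$. The first formula then gives $DN_1>0$, a contradiction. So all zeros of $N_1$ are upward, $y_*$ is the only one, and $DG<0$.

Likewise, $N_2=0$ and $DN_2\ge0$ would give $DH\le0$. Since $|2-m-2\delta m|\le2-m$, the second formula would give $DN_2<0$. So $y_*$ is the only zero of $N_2$, it is downward, and $DH>0$. This proves (d).

\emph{Step 4: infinity.}
By \eqref{alg}, $2-m=(\omega Q-2)/(V^2-1)=O(y^{-2})$. The function $u=y(\omega-1)$ satisfies $u'=-\omega(2-m)$, so $u$ and $Q$ have limits. With $r=1/y$ and $\omega=1+ru$,
\[
\frac{du}{dr}=\frac{\omega(\omega Q-2)}{\omega^2-r^2},\qquad \frac{dQ}{dr}=-\frac{rQ(\omega Q-2)}{\omega^2-r^2}.
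\]
This system is analytic at $r=0$, which proves (e).
\end{proof}

\section{Deferred proof from Section \ref{sec:ext}}\label{sec:defwindow}
\begin{proof}[Proof of Lemma \ref{lem:window}]
Throughout, $\lambda=0$ and $0\le\tau\le0.4$.

\emph{Step 1: the coefficients.}
From $\tanh\tau\le\xi\le1.09\tau$ we get $0.94\tau\le\xi\le0.436$. Integrating the lower bound for $Da$ in Lemma \ref{lem:profile}(c) gives $a\ge a_*$. Then \eqref{bg}, with $a\ge0.32$ and $\delta<\frac29$, gives $Da\le0.367$. Also $a\le0.37+0.218\tau<0.46$. Hence $2.64\tau\le\log V^2\le2.83\tau$, and
\[
1.63\tau\le c_1\le\frac{2.83\tau}{1+1.41\tau},\qquad \frac{e^{-2.5\tau}}{y_*}\le\frac\omega{V^2}\le0.44 .
\]
Since $c_0=2a+2\xi-(1+a)c_1$, these bounds imply
\begin{equation}\label{c0}
c_{0*}-2.3\tau\le c_0\le1,\qquad 2\le c_0+c_1/\tau\le3.6 .
\end{equation}

Next, $k_*=6+12a_*\in[9.84,10.44]$. By Lemma \ref{lem:profile}(a) and (d), we have $G\le\min(0.4025,\frac{1-\xi}2)$ and $-\xi\le G-G_*\le0$. Therefore
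\begin{equation}\label{kgamma}
5.6\tau\le k-k_*\le11\tau,\qquad k\le14.2,\qquad \gamma\le0.66,\qquad -1.7\tau\le\gamma-\gamma_*\le0.6\tau .
\end{equation}

Finally, $q_*=(6-2y_*)y_*\in[2.98,3.16]$ and $Q_*\exp(\tau-0.545\tau^2)\le Q\le4.74m$. In particular $Q\ge6$ for $\tau\ge0.31$. Using $1/\omega\le y_*$ and $-\omega Dq=(2-m)Q+a(6-Q)$, we get
\begin{equation}\label{q}
q\ge\max(q_*-13\tau,\,-2),\qquad q\le q_*-8.9\tau\ \ (\tau\le0.31),\qquad q\le0\ \ (\tau\ge0.31).
\end{equation}

Let $U_0,U_1$ solve $D^2U=\xi DU+6U$ with data $(1,0)$ and $(0,1)$ at $\tau=0$. Let $U_2$ solve $D^2U=\xi DU+6U+\tau$ with zero data. Comparison with the power series solutions for $\xi=0$ and $\xi=1.09\tau$ gives
\begin{gather*}
3\tau^2\le U_0-1\le3.4\tau^2,\qquad \tau\le U_1\le\tau+1.3\tau^3,\qquad U_2\le0.18\tau^3,\\
6\tau\le DU_0\le7.5\tau,\qquad 1\le DU_1\le1+4.1\tau^2,\qquad DU_2\le0.57\tau^2 .
\end{gather*}

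\emph{Step 2: the edges of the cone.}
At $y_*$, equation \eqref{sys2} reads $2a_*J=k_*\psi-\gamma_*p-q_*\sigma$, with $\gamma_*=2a_*(1+a_*)/(1+2a_*)$. So \eqref{cone} consists of three linear inequalities for $(\sigma,\psi,p)(y_*)$. Imposing equality in two of them, with $\psi=1$, defines three solutions A, B, C. Their initial values $b=p(y_*)$, $\sigma_0=\sigma(y_*)$ and $J_0=J(y_*)$ lie in the following ranges when $0.32\le a_*\le0.37$. The last column defines a constant $M$.
\[
\begin{array}{c|cccc}
 & b & \sigma_0 & J_0 & M\\ \hline
\mathrm A & 2.4 & [0.22,\,0.25] & [11,\,12.4] & 75\\
\mathrm B & 2.4 & [2.72,\,3.03] & 0 & 68\\
\mathrm C & [-1.9,\,-1.18] & [3.3,\,3.9] & 0 & 40
\end{array}
\]
Each satisfies the remaining inequality strictly. So $X$ is a nonzero combination of A, B, C with nonnegative coefficients, and it suffices to treat these three.

\emph{Step 3: a bootstrap.}
Assume that on some interval $[0,\tau_1]$,
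\begin{equation}\label{boot}
0\le J\le J_0+M\tau .
\end{equation}
Then \eqref{sys1} gives
\begin{equation}\label{picard}
\begin{gathered}
1+bU_1+(1-\tfrac{J_0}6)(U_0-1)-MU_2\le\psi\le U_0+bU_1,\\
\sigma_0\le\sigma\le\sigma_0+0.44J_0\tau+0.22M\tau^2 .
\end{gathered}
\end{equation}
The derivatives of the bounds for $\psi$ are bounds for $p$. In particular $\psi$ is bounded below by
\[
\mathrm A\colon\ 1+2.4\tau-3.63\tau^2-13.5\tau^3,\qquad \mathrm B\colon\ 1+2.4\tau-2\tau^2,\qquad \mathrm C\colon\ 1-1.9\tau+3\tau^2-9.67\tau^3 .
\]
All three are positive on $[0,0.4]$. The identity
\[
D(3\psi-p)=-(3-\xi)(3\psi-p)+3(1-\xi)\psi+J
\]
then shows that $p\le3\psi$. Hence $k\psi-\gamma p\ge7.86\psi$.

We use the following comparison principle. If $F$ is $C^1$ and $c_1DF+c_0F\ge0$ on $[0,\tau_1]$, then $F\ge0$ there. It holds because $c_{0*}>0$, so the integrating factor vanishes at $\tau=0$. Write
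\[
S-c_{0*}J_0=\Sigma_1+\Sigma_2+\Sigma_3,\qquad \Sigma_1=k\psi-k_*,\quad \Sigma_2=\gamma_*b-\gamma p,\quad \Sigma_3=q_*\sigma_0-q\sigma .
\]

\emph{Upper bound for $J$.}
By \eqref{kgamma}, \eqref{q} and \eqref{picard},
\begin{gather*}
\Sigma_1\le11\tau+14.2(\psi-1)_+,\qquad \Sigma_2\le0.66(b-p)_++(1.7b_++0.6b_-)\tau,\\
\Sigma_3\le\big(13\sigma_0+0.88(J_0+0.2M)\big)\tau .
\end{gather*}
The table lists upper bounds for the indicated quantities divided by $\tau$.
\[
\begin{array}{c|cc|cccc|c}
 & (\psi-1)_+ & (b-p)_+ & \Sigma_1 & \Sigma_2 & \Sigma_3 & (c_{0*}-c_0)J_0 & S-c_0J_0\\ \hline
\mathrm A & 4.26 & 25.2 & 71.5 & 20.8 & 27.4 & 28.6 & 148.3\\
\mathrm B & 4.26 & 9.6 & 71.5 & 10.5 & 51.4 & 0 & 133.4\\
\mathrm C & 0.18 & 6.3 & 13.6 & 5.3 & 57.8 & 0 & 76.7
\end{array}
\]
In each case $S-c_0J_0\le2M'\tau$ with $M'<M$. By \eqref{c0} and the comparison principle, $J\le J_0+M'\tau$.

\emph{Lower bound for $J$.}
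For $\tau\ge0.31$ we have $q\le0$, so $S\ge7.86\psi>0$ in all three cases. For $\tau\le0.31$ we use $\tau(q_*-8.9\tau)\le0.281$.

In case A with $\tau\le0.31$, we have $\psi\ge0.99$ and $q\sigma\le3.16\cdot0.25+0.281\cdot10.6<3.8$. So $S\ge3.5$, and $J\ge3.5$ on this range.

In case B, on the whole interval,
\begin{gather*}
\Sigma_1\ge\big((9.84+5.6\tau)(2.4-2\tau)+5.6\big)\tau\ge24.9\tau,\\
\Sigma_2\ge-0.66(7.5\tau+9.84\tau^2)-1.44\tau\ge-9\tau .
\end{gather*}
Moreover $\Sigma_3\ge(8.9\cdot2.72-0.281\cdot0.22\cdot68)\tau\ge20\tau$ for $\tau\le0.31$, and $\Sigma_3\ge q_*\sigma_0\ge20\tau$ afterwards. So $S\ge35\tau$, and $J\ge9.7\tau$ by \eqref{c0}.

In case C with $\tau\le0.31$, we have $\psi\ge1-1.9\tau\ge0.41$. Therefore
\begin{gather*}
\Sigma_1\ge(-10.44\cdot1.9+5.6\cdot0.41)\tau,\qquad \Sigma_2\ge-(0.66\cdot7.5+1.7\cdot1.9)\tau,\\
\Sigma_3\ge(8.9\cdot3.3-0.281\cdot0.22\cdot40)\tau .
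\end{gather*}
Adding these gives $S\ge\tau$.

Thus $S>0$ and $J>0$ on $(0,\tau_1]$ in every case, and \eqref{boot} is strictly improved. To start the bootstrap, note that for small $\tau$ the bounds for $\psi,p,\sigma$ hold up to $O(\tau^2)$ without assuming \eqref{boot}. So the improved bounds for $J$ hold up to $O(\tau^2)$, and \eqref{boot} is true on some initial interval. By continuity it holds on $[0,0.4]$. This proves all the claims except the last.

\emph{Step 4: the sign of $\E_-$.}
At the sonic point, $y_*^3\E_-=y_*(\kappa_*-3)\sigma_0-b+3a_*$. By \eqref{kappa}, \eqref{monotone} and Step 1,
\[
y_*^3\,\E_-\big|_{\tau=0.4}\ \ge\ 0.278\,\sigma_0-b+0.96+3.12\int_0^{0.4}Je^{-4.5\tau}\,d\tau .
\]
In case C this is positive because $b<0$. For the other cases we use $\int_0^{0.31}e^{-4.5\tau}d\tau>0.167$ and $\int_0^{0.4}\tau e^{-4.5\tau}d\tau>0.0265$. In case A the right side exceeds
\[
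-1.44+3.12\cdot3.5\cdot0.167>0.3 .
\]
In case B it exceeds
\[
0.278\cdot2.72-1.44+3.12\cdot9.7\cdot0.0265>0.1 .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{cgss} G. Cao-Labora, J. G\'omez-Serrano, J. Shi and G. Staffilani, \emph{Non-radial implosion for compressible Euler and Navier--Stokes in $\mathbb T^3$ and $\R^3$}, arXiv:2310.05325.
\bibitem{chr} D. Christodoulou, \emph{The instability of naked singularities in the gravitational collapse of a scalar field}, Ann. of Math. (2) \textbf{149} (1999).
\bibitem{crsand} S. Cicortas, I. Rodnianski and E. Sandine, \emph{Instability of self-similar implosions for the compressible Euler equations}, arXiv:2611.07762.
\bibitem{crs} C. Collot, P. Rapha\"el and J. Szeftel, \emph{On the stability of type I blow up for the energy super critical heat equation}, Mem. Amer. Math. Soc. \textbf{260} (2019).
\bibitem{en} K.-J. Engel and R. Nagel, \emph{One-parameter semigroups for linear evolution equations}, Springer, 2000.
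\bibitem{grenier} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. \textbf{53} (2000).
\bibitem{ghj} Y. Guo, M. Had\v zi\'c and J. Jang, \emph{Larson--Penston self-similar gravitational collapse}, Comm. Math. Phys. \textbf{386} (2021).
\bibitem{ghjs} Y. Guo, M. Had\v zi\'c, J. Jang and M. Schrecker, \emph{Nonlinear stability of the Larson--Penston collapse}, arXiv:2509.12435.
\bibitem{hm} T. Hanawa and T. Matsumoto, \emph{Growth of a bar perturbation during isothermal collapse}, Astrophys. J. \textbf{521} (1999).
\bibitem{hm2} T. Hanawa and T. Matsumoto, \emph{Stability of a dynamically collapsing gas sphere}, Publ. Astron. Soc. Japan \textbf{52} (2000).
\bibitem{hn} T. Hanawa and K. Nakayama, \emph{Stability of similarity solutions for a gravitationally contracting isothermal sphere: convergence to the Larson--Penston solution}, Astrophys. J. \textbf{484} (1997).
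\bibitem{hartman} P. Hartman, \emph{Ordinary differential equations}, Wiley, 1964.
\bibitem{hunter} C. Hunter, \emph{The collapse of unstable isothermal spheres}, Astrophys. J. \textbf{218} (1977).
\bibitem{lai} D. Lai, \emph{Global nonradial instabilities of dynamically collapsing gas spheres}, Astrophys. J. \textbf{540} (2000).
\bibitem{larson} R. B. Larson, \emph{Numerical calculations of the dynamics of a collapsing proto-star}, Mon. Not. R. Astron. Soc. \textbf{145} (1969).
\bibitem{lms} C. C. Lin, L. Mestel and F. H. Shu, \emph{The gravitational collapse of a uniform spheroid}, Astrophys. J. \textbf{142} (1965).
\bibitem{mh} H. Maeda and T. Harada, \emph{Critical phenomena in Newtonian gravity}, Phys. Rev. D \textbf{64} (2001).
\bibitem{mrrs} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, \emph{On the implosion of a compressible fluid II: Singularity formation}, Ann. of Math. (2) \textbf{196} (2022).
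\bibitem{penston} M. V. Penston, \emph{Dynamics of self-gravitating gaseous spheres III}, Mon. Not. R. Astron. Soc. \textbf{144} (1969).
\bibitem{sandine} E. Sandine, \emph{Hunter self-similar implosion profiles for the gravitational Euler--Poisson system}, arXiv:2310.18870.
\bibitem{sandine2} E. Sandine, \emph{Hunter-type implosion profiles for energy-supercritical polytropic equations of state}, arXiv:2508.05817.
\end{thebibliography}

\end{document}
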